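\documentclass[12pt,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\numberwithin{equation}{section}

\begin{document}

\title[The Hasse principle in type $E_8$]{The Hasse principle for groups of type $E_8$ that split over $k(\sqrt{-1})$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $k$ be a formally real field of virtual cohomological dimension at most $2$. We show that two $k$--groups of type $E_8$ which split over $k(\sqrt{-1})$ are isomorphic as soon as they are isomorphic over every real closure of $k$. In type $E_8$, the Hasse principle conjecture II of Colliot-Th\'el\`ene and Scheiderer is therefore a consequence of Serre's conjecture II, and it holds unconditionally for $0$--cycles of degree one.
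\end{abstract}

\maketitle

\noindent{\bf Keywords:} Linear algebraic groups, Galois cohomology, Hasse principle, spaces of orderings.

\medskip

\noindent{\bf MSC: 11E72, 12D15, 20G41}.

\section{Introduction}

Let $k$ be a formally real field and put $k'=k(\sqrt{-1})$. We denote by $\Omega$ the space of orderings of $k$ and by $k_\xi$ the real closure of $k$ at $\xi\in\Omega$. \emph{Throughout the paper we assume that $\cd(k')\leq 2$.} For a semisimple simply connected $k$--group $G$, the Hasse principle conjecture II of Colliot-Th\'el\`ene and Scheiderer (see \cite{BP,G2}) predicts that the map
\begin{equation}\label{eq_HP}
H^1(k,G)\longrightarrow \prod_{\xi\in\Omega}H^1(k_\xi,G)
\end{equation}
is injective. It is the real counterpart of Serre's conjecture II, which predicts that $H^1(k',G)=1$.

The conjecture is known for number fields (Kneser, Harder, and Chernousov \cite{C1} for $E_8$; see \cite[Ch.~6]{PR}) and when $\cd(k')\leq 1$ (Scheiderer \cite{Sc}). Over a general $k$, Bayer-Fluckiger and Parimala proved it for classical groups and for types $G_2$ and $F_4$ \cite{BP}. Chernousov proved that \eqref{eq_HP} has trivial kernel for quasi-split groups of types $D_4$, $E_6$ and $E_7$ \cite{C2}.

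In type $E_8$ there are two separate problems. The first is Serre's conjecture itself, which says that every group of type $E_8$ splits over $k'$. The second is the descent from $k'$ to $k$. Over a number field, the descent uses the fact that the signs of an element can be prescribed freely. This fails already for $\RR(x,y)$, which has \emph{$4$--element fans}, that is, sets of four orderings such that each element of $k^\times$ is negative at an even number of them. We solve the second problem for every $k$.

Over a real closed field there are three groups of type $E_8$, whose Killing forms have signatures $-248$ (the anisotropic group), $-24$ and $8$ (the split group). A $k$--group $G$ of type $E_8$ thus defines a locally constant function $s_G:\Omega\to\{-248,-24,8\}$.

\begin{theorem}\label{main}
(1) Let $G$ and $G'$ be $k$--groups of type $E_8$ which split over $k'$. If $s_G=s_{G'}$, then $G$ and $G'$ are isomorphic.

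\smallskip

(2) A locally constant function $s:\Omega\to\{-248,-24,8\}$ is equal to $s_G$ for such a group $G$ if and only if it satisfies the following condition:

\smallskip

$(*)$ If $\{\xi_1,\xi_2,\xi_3,\xi_4\}$ is a $4$--element fan and $s(\xi_1)=s(\xi_2)=-248$, then $s(\xi_3)=s(\xi_4)$.
\end{theorem}

A group $G$ of type $E_8$ is its own automorphism group, so that $H^1(k,G)$ classifies the $k$--groups of type $E_8$. Part (1) gives at once the following.

\begin{corollary}\label{cor_HP}
If Serre's conjecture II holds for the split group of type $E_8$ over $k'$, then \eqref{eq_HP} is injective for every $k$--group $G$ of type $E_8$.
\end{corollary}

Serre's conjecture II in type $E_8$ is open in general and we do not prove it. Its known cases suffice, however, for the next statement, in which there is no splitting hypothesis.

\begin{corollary}\label{cor_cycle}
Let $X$ be a torsor under an arbitrary $k$--group of type $E_8$. If $X(k_\xi)\neq\emptyset$ for all $\xi\in\Omega$, then $X$ has a $0$--cycle of degree one.
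\end{corollary}

Let us describe the proof of Theorem \ref{main}. A group of type $E_8$ which splits over $k'$ comes from a hermitian form of rank $9$. It depends only on the function $n:\Omega\to\{0,2,4,6,8\}$ counting the negative entries of that form. The real closures do not distinguish $2$ from $6$, nor $4$ from $8$. If the form represents $a$, then a subgroup of type $D_8$ allows us to make these exchanges at the orderings where $a<0$ (section 2). The reduction to a torus and the use of classical subgroups are standard devices, see \cite{W}, \cite[Ch.~6]{PR} and \cite{C2,G1}. The new point is that finitely many such operations bring $n$ to a normal form with values in $\{0,4,6\}$ (section 3). This step replaces approximation, and it rests on Marshall's local-global theorems for spaces of orderings, which are recalled in the appendix.

\section{Cocycles with values in a torus}

For $a\in k^\times$, we denote by $\nu(a):\Omega\to\{0,1\}$ the characteristic function of the set $\{a<0\}$ of orderings at which $a$ is negative. We call $\nu(a)$ a \emph{sign function}. If $M$ is a lattice, we write the group $M\otimes k^\times$ additively. For $\xi\in\Omega$, the homomorphism $k^\times\to\ZZ/2\ZZ$, $a\mapsto\nu(a)(\xi)$, induces a map $M\otimes k^\times\to M/2M$, denoted by $t\mapsto t(\xi)$.

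Let $\varepsilon_1,\dots,\varepsilon_9$ be the standard orthonormal basis of $\QQ^9$ and let $\varepsilon$ be the sum of these vectors. We realize the root system $\Phi$ of type $E_8$ as the set of vectors
$$
\varepsilon_i-\varepsilon_j \quad\hbox{and}\quad \pm\alpha_{ijl},\qquad \alpha_{ijl}=\varepsilon_i+\varepsilon_j+\varepsilon_l-\tfrac13\varepsilon,
$$
where the indices are distinct. We identify roots with coroots. The lattice $\Lambda=\ZZ\Phi$ contains $A=\{x\in\ZZ^9\mid \sum x_i=0\}$ with index $3$, so that $A/2A=\Lambda/2\Lambda$.

Let $G_0$ be the twist of the split group of type $E_8$ by the Chevalley involution along $k'/k$. It comes from the usual $\QQ$--form of the compact group, so its Killing form is negative definite at all orderings. It has a maximal torus $T$, split by $k'$, whose cocharacter lattice is $\Lambda$. The generator $\sigma$ of $\Gal(k'/k)$ acts on $\Lambda$ by $-1$. The $2$--torsion subgroup $T[2]$ is the constant group $\Lambda/2\Lambda$, whence
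$$
H^1(k,T[2])=\Lambda\otimes (k^\times/k^{\times 2}).
$$
For $t\in\Lambda\otimes k^\times$, we denote by $G_t$ the twist of $G_0$ by the corresponding cocycle. It still contains $T$.

\begin{lemma}\label{lem_torus}
The $k$--groups of type $E_8$ which split over $k'$ are, up to isomorphism, the groups $G_t$ with $t\in A\otimes k^\times$.
\end{lemma}

\begin{proof}
The group $G_t$ splits over $k'$ because $T$ does. Conversely, assume that $G_{k'}$ is split. The Weil restriction to $k$ of its variety of Borel subgroups is rational, so its $k$--points are dense. There is then a Borel subgroup $B$ of $G_{k'}$ opposite to $\sigma(B)$. The split maximal torus $B\cap\sigma(B)$ descends to a $k$--torus $T'$ of $G$. The element $\sigma$ sends the positive roots to the negative ones. It thus acts by $-1$, the Dynkin diagram having no symmetry.

Choose an isomorphism $f:(G_0,T)_{k'}\to(G,T')_{k'}$. Its restriction to $T$ is defined over $k$. Hence $f^{-1}\circ\sigma(f)$ fixes $T$ pointwise and is given by an element of $T(k')$. So the class of $G$ comes from $H^1(k,T)$. This group is killed by $2$, so it is a quotient of $H^1(k,T[2])=A\otimes(k^\times/k^{\times2})$.
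\end{proof}

Let $\Psi$ be a closed root subsystem of $\Phi$. It is stable under the Galois action, so it defines a semisimple $k$--subgroup of $G_t$. We denote by $H_{\Psi,t}$ the simply connected cover of this subgroup. It has a maximal torus with cocharacter lattice $\ZZ\Psi$. Each $u\in\ZZ\Psi\otimes k^\times$ thus defines a class $[u]\in H^1(k,H_{\Psi,t})$. Twisting by $u$ changes $G_t$ into $G_{t+u}$ and $H_{\Psi,t}$ into $H_{\Psi,t+u}$. For $\Psi=\{\pm\gamma\}$, we have
\begin{equation}\label{eq_rank1}
H_{\{\pm\gamma\},t}\cong\SU\bigl(k'/k,\langle 1,\gamma(t)\rangle\bigr),
\end{equation}
where $\gamma(t)\in k^\times$ is the image of $t$ under $\langle\gamma,\cdot\rangle\otimes\mathrm{id}$.

We use the theorem of Bayer-Fluckiger and Parimala \cite{BP} in the following form: \emph{the map \eqref{eq_HP} has trivial kernel for every simply connected $k$--group of type $A_8$ or $D_8$.}

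\begin{lemma}\label{lem_Weyl}
Assume that $\Psi$ is of type $A_8$ or $D_8$. Let $t\in\Lambda\otimes k^\times$ and $u\in\ZZ\Psi\otimes k^\times$. Assume that for each $\xi\in\Omega$ there are a lift $x\in\Lambda$ of $t(\xi)$ and an element $w$ of the Weyl group $W(\Psi)$ such that the class of $w(x)-x$ in $\ZZ\Psi/2\ZZ\Psi$ is $u(\xi)$. Then $G_{t+u}\cong G_t$.
\end{lemma}

\begin{proof}
By \cite{BP}, it is enough to show that $[u]$ becomes trivial over each $R=k_\xi$. Over $R$, the cocycles attached to $t$ and $u$ are those attached to $x\otimes(-1)$ and $(w(x)-x)\otimes(-1)$. Write $w=s_{\gamma_r}\cdots s_{\gamma_1}$ as a product of reflections with $\gamma_j\in\Psi$. Put $x^{(0)}=x$ and $x^{(j)}=s_{\gamma_j}(x^{(j-1)})$, and let $c_j\in H^1(R,H_{\Psi,t})$ be the class of $(x^{(j)}-x)\otimes(-1)$. Then $c_0=1$ and $c_r=[u]_R$, so we need only prove that $c_j=c_{j-1}$.

Put $\gamma=\gamma_j$ and $y=x^{(j-1)}$, so that $x^{(j)}=y-\langle\gamma,y\rangle\gamma$. If $\langle\gamma,y\rangle$ is even, the two cocycles are equal. Assume that it is odd. The twisting bijection \cite[I.5.3]{Se} sends $c_{j-1}$ to the trivial class of $H^1(R,H_{\Psi,\,y\otimes(-1)})$, and it sends $c_j$ to the class of $\gamma\otimes(-1)$. The latter comes from $H^1(R,H_{\{\pm\gamma\},\,y\otimes(-1)})$. By \eqref{eq_rank1}, this last group is $\SU(\langle1,-1\rangle)\cong\SL_2$, whose $H^1$ is trivial.
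\end{proof}

We denote by $\cS_r$ the set of functions $\Omega\to\ZZ$ which are sums of $r$ sign functions, and we put
$$
\cN=\{n\in\cS_9\mid n \hbox{ takes only even values}\}.
$$
We say that $m\in\cS_r$ \emph{represents} $a\in k^\times$ if $m-\nu(a)\in\cS_{r-1}$. For elements of $\cN$, this always refers to $r=9$.

The group $A\otimes k^\times$ consists of the tuples $t=(t_1,\dots,t_9)$ of elements of $k^\times$ with product $1$. Such a tuple defines $n_t=\sum\nu(t_i)\in\cN$. Each $n=\sum\nu(a_i)\in\cN$ arises in this way: the product of the $a_i$ is totally positive, and we can divide $a_1$ by it without changing $\nu(a_1)$.

\begin{proposition}\label{prop_group}
(1) For $t\in A\otimes k^\times$, the isomorphism class of $G_t$ depends only on $n=n_t$. We denote it by $G(n)$.

\smallskip

(2) The value $s_{G(n)}(\xi)$ is $-248$ if $n(\xi)=0$, it is $-24$ if $n(\xi)\in\{2,6\}$, and it is $8$ if $n(\xi)\in\{4,8\}$.

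\smallskip

(3) Assume that $n,n'\in\cN$ represent the same element $a$, that $n=n'$ on $\{a>0\}$, and that $n\equiv n'\pmod 4$ on $\{a<0\}$. Then $G(n)=G(n')$.
\end{proposition}

\begin{proof}
We identify $A/2A$ with the set of subsets of even cardinality of $\{1,\dots,9\}$, by sending $x$ to $\{i\mid x_i\hbox{ is odd}\}$. Then $t(\xi)$ is the set of indices $i$ such that $t_i$ is negative at $\xi$.

\smallskip

(1) If $n_t=n_{t'}$, the sets $t(\xi)$ and $t'(\xi)$ differ by a permutation for each $\xi$. We apply Lemma \ref{lem_Weyl} to $u=t'-t$ and to the subsystem $\{\varepsilon_i-\varepsilon_j\}$ of type $A_8$.

\smallskip

(2) The signature is $2e-248$, where $e$ is the number of roots having odd scalar product with $t(\xi)$. With $p=n(\xi)$, we find
$$
e=2p(9-p)+2p\binom{9-p}{2}+2\binom p3 .
$$
For $p=0,2,4,6,8$, this gives $e=0,112,128,112,128$.

\smallskip

(3) We can write $n=n_t$ and $n'=n_{t'}$ with $t_9=t'_9=a$. Then $u=t'-t$ belongs to $A'\otimes k^\times$, where $A'=\{x\in A\mid x_9=0\}$. We consider
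$$
\Psi=\{\varepsilon_i-\varepsilon_j,\ \pm\alpha_{ij9}\mid 1\leq i,j\leq 8,\ i\neq j\}.
$$
These are the roots having even scalar product with $(1,\dots,1,-8)$, so $\Psi$ is a closed subsystem. It is of type $D_8$, since it consists of the $\pm e_i\pm e_j$ for the orthonormal vectors $e_i=\varepsilon_i+\frac12\varepsilon_9-\frac16\varepsilon$, $1\leq i\leq 8$. Also $A'\subset\ZZ\Psi$, and $W(\Psi)$ contains the permutations of the first eight coordinates.

Fix $\xi$ and put $N=t(\xi)$, $N'=t'(\xi)$. It is enough to find lifts $x,x'\in A$ of $N,N'$ which have the same ninth coordinate and are conjugate under $W(\Psi)$. Indeed, $x'-x\in A'$ then lifts $u(\xi)\in A'/2A'$, and Lemma \ref{lem_Weyl} applies.

The index $9$ belongs to both of $N$, $N'$ or to neither. If $|N|=|N'|$, a permutation of the first eight coordinates suffices. Otherwise $9\in N\cap N'$, and by symmetry we may assume that $|N'|=|N|+4$. Then $|N|\leq4$, and after a permutation we may assume that $N$ is disjoint from $\{1,2,3,4\}$. As $N\cap\{5,6,7,8\}$ has odd cardinality, $N$ has a lift of the shape
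$$
x=(2,0,0,0,x_5,x_6,x_7,x_8,-1)\in A.
$$
The roots $\alpha_{129}$ and $\alpha_{349}$ are orthogonal, and their scalar products with $x$ are $1$ and $-1$. The product of the two reflections therefore sends $x$ to
$$
x-\alpha_{129}+\alpha_{349}=x-\varepsilon_1-\varepsilon_2+\varepsilon_3+\varepsilon_4 .
$$
This vector lifts $N\cup\{1,2,3,4\}$, and a permutation of its first eight coordinates provides $x'$.
\end{proof}

\section{A normal form for sums of sign functions}

We define $\kappa:\{0,2,4,6,8\}\to\{0,4,6\}$ by $\kappa(2)=6$, $\kappa(8)=4$ and $\kappa(p)=p$ otherwise. By Proposition \ref{prop_group}.(2), the functions $s_{G(n)}$ and $\kappa\circ n$ determine each other.

\begin{proposition}\label{prop_normal}
For each $n\in\cN$, we have $\kappa\circ n\in\cN$ and $G(n)=G(\kappa\circ n)$.
\end{proposition}

The proof takes place on finite subsets of $\Omega$ of a special kind. A \emph{block} is a nonempty finite set $Y\subset\Omega$, partitioned into pairs, such that the restrictions to $Y$ of the sign functions are exactly the following functions $Y\to\{0,1\}$:

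\smallskip

-- those which are constant on every pair, which we call \emph{even};

-- those which are nonconstant on every pair, which we call \emph{odd}.

\smallskip

\noindent A \emph{basic set} is a subset of $\Omega$ of the shape $\{c_1>0,\dots,c_l>0\}$ with $c_j\in k^\times$. The following local-global principle is proved in the appendix.

\begin{proposition}\label{prop_LG}
(1) Let $m:\Omega\to\{0,\dots,r\}$ be locally constant. If the restriction of $m$ to each block is a sum of $r$ sign functions, then $m\in\cS_r$.

\smallskip

(2) Let $m\in\cS_r$ and let $B$ be a basic set on which $m>0$. Assume that the restriction of $m$ to each block $Y$ is a sum of $r$ sign functions, one of which equals $1$ on $B\cap Y$. Then $m$ represents an element which is negative on $B$.
\end{proposition}

These conditions are easy to test. Let $Y$ be a block, and suppose that $m:Y\to\ZZ$ is a sum of $r$ sign functions, exactly $d$ of which are odd. On a pair where $m$ has values $(p,q)$, the numbers of terms with values $(1,0)$, $(0,1)$, $(1,1)$, $(0,0)$ are respectively
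\begin{equation}\label{eq_count}
\frac{p-q+d}{2},\qquad \frac{q-p+d}{2},\qquad \frac{p+q-d}{2},\qquad r-\frac{p+q+d}{2}.
\end{equation}
They are nonnegative integers if and only if
\begin{equation}\label{eq_adm}
d\equiv p+q \pmod 2\quad\hbox{and}\quad |p-q|\leq d\leq\min(p+q,\,2r-p-q).
\end{equation}
Given $r$ and any function $m:Y\to\ZZ$, we say that $d$ is \emph{admissible} for $m$ if \eqref{eq_adm} holds on every pair. In that case $m$ is indeed a sum of $r$ sign functions with $d$ odd terms. Moreover, by the definition of a block, the values counted in \eqref{eq_count} can be distributed among the odd terms, and among the even terms, \emph{independently on each pair}. This has two consequences for any nonempty collection of pairs.

\smallskip

(E) If $p+q>d$ on these pairs, we can arrange that one term has values $(1,1)$ on all of them.

\smallskip

(O) If these pairs are ordered so that $p-q+d>0$, we can arrange that one term has values $(1,0)$ on all of them.

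\medskip

If $n\in\cN$ represents $a$, we define a function $n^a$ on $\Omega$ by
$$
n^a=\kappa\circ n\ \hbox{ on }\{a<0\},\qquad n^a=n\ \hbox{ on }\{a>0\}.
$$
Since $n\geq\nu(a)$, the function $n^a$ takes only the values $4$ and $6$ on $\{a<0\}$.

\begin{lemma}\label{lem_move}
If $n\in\cN$ represents $a$, then $n^a\in\cN$ and $G(n^a)=G(n)$.
\end{lemma}

\begin{proof}
Put $m=n-\nu(a)\in\cS_8$ and $m'=n^a-\nu(a)$. By Proposition \ref{prop_group}.(3), it is enough to show that $m'\in\cS_8$. On $\{a>0\}$, the function $m'=m$ has even values. On $\{a<0\}$, the function $m$ has odd values, $m'$ has values in $\{3,5\}$, and $m'\equiv m\pmod 4$. Let $Y$ be a block and let $d$ be admissible for $m|_Y$, with $r=8$. By Proposition \ref{prop_LG}.(1), we have to find an integer which is admissible for $m'|_Y$.

\smallskip

\noindent{\it Case (i): $\nu(a)$ is even on $Y$.} Then $d$ is even, and we claim that it is still admissible. The pairs contained in $\{a>0\}$ are unchanged. Let $(p,q)$ be the values of $m$ on a pair contained in $\{a<0\}$. If $p\equiv q\pmod 4$, then $p+q\neq 8$, so that $d\leq6$. The new values are $(3,3)$ or $(5,5)$, which allow all even $d\in[0,6]$. If $p\not\equiv q\pmod4$, then $d\geq2$. The new values are $3$ and $5$, which allow all even $d\in[2,8]$.

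\smallskip

\noindent{\it Case (ii): $\nu(a)$ is odd on $Y$.} Then $d$ is odd. We claim that the integer $d'\in\{3,5\}$ congruent to $d$ modulo $4$ is admissible. On each pair, suitably ordered, $m$ has values $(p,q)$ and $m'$ has values $(p',q)$, where $q$ is even, $p'\in\{3,5\}$ and $p'\equiv p\pmod 4$. If $q\in\{2,4,6\}$, then $|p'-q|\leq3$ and $5\leq p'+q\leq 11$, so both $3$ and $5$ are allowed. If $q=0$, then $d=p$, whence $d'=p'$. If $q=8$, then $d=8-p$, whence $d'=8-p'$. In each case \eqref{eq_adm} holds for $(p',q)$ and $d'$.
\end{proof}

We now need enough represented elements to remove the values $8$ and $2$.

\begin{lemma}\label{lem_eight}
Let $n\in\cN$ and let $B$ be a basic set on which $n=8$. Then $n$ represents an element which is negative on $B$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{prop_LG}.(2) with $r=9$. Let $Y$ be a block which meets $B$, and let $d$ be admissible for $n|_Y$. We consider the pairs on which $n$ takes the value $8$. If one of them has values $(8,8)$, then $d\leq2$ and (E) applies to these pairs. Otherwise they all have values $(8,q)$ with $q<8$, and (O) applies.
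\end{proof}

\begin{lemma}\label{lem_two}
Let $n\in\cN$ be such that $n\leq 6$, and assume that $n$ represents $a$ and $b$. Let $B$ be a basic set on which $n=2$ and $b<0$. Then $n^a$ represents an element which is negative on $B'=B\cap\{a>0\}$.
\end{lemma}

\begin{proof}
We have $n^a\leq6$, and $n^a=2$ on the basic set $B'$. We apply Proposition \ref{prop_LG}.(2) with $r=9$. Let $Y$ be a block which meets $B'$. The values on a pair are listed below in increasing order.

\smallskip

\noindent{\it Case (i): $n^a$ has values $(0,2)$ or $(2,2)$ on some pair.} This pair lies in $\{a>0\}$, so $\nu(a)$ is even on $Y$ and $n$ has the same values on that pair. Write $n|_Y$ as a sum of nine sign functions, one of which is $\nu(b)$, and let $d$ be the number of odd terms. By \eqref{eq_adm}, $d$ is even and $d\leq4$.

On a pair contained in $\{a<0\}$, the values of $n^a$ are $(4,4)$, $(6,6)$ or $(4,6)$. In the last case the two values of $n$ are distinct, so that $d\geq2$. Thus $d$ is admissible for $n^a|_Y$. We can then write $n^a|_Y$ as a sum of nine sign functions while keeping the previous terms unchanged on the pairs contained in $\{a>0\}$. The term which replaces $\nu(b)$ equals $1$ on $B'\cap Y$.

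\smallskip

\noindent{\it Case (ii): there is no such pair.} The pairs which meet $B'$ then have values $(2,4)$ or $(2,6)$ under $n^a$. Hence an integer $d$ admissible for $n^a|_Y$ satisfies $d\geq2$, and the values $(0,0)$ do not occur. If the values $(0,4)$ occur, then $d=4$, and (E) applies to the pairs meeting $B'$. Otherwise, the values on every pair are among
$$
(0,6),\quad(2,4),\quad(2,6),\quad(4,4),\quad(4,6),\quad(6,6),
$$
and the integer $6$ is admissible. Since $2-q+6>0$ for $q=4,6$, we can apply (O) with $d=6$ to the pairs meeting $B'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_normal}]
Replacing $n$ by $n^a$ changes neither $\kappa\circ n$ nor $G(n)$ (Lemma \ref{lem_move}). It is thus enough to reach a function with values in $\{0,4,6\}$ by finitely many such replacements. If $n=\sum_{i=1}^9\nu(a_i)$, then prescribing the signs of the $a_i$ cuts $\Omega$ into finitely many basic sets, on each of which $n$ is constant.

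\smallskip

\noindent{\it Removal of the value $8$.} Write $\{n=8\}=B_1\cup\dots\cup B_l$ with basic sets $B_j$. If $l>0$, then by Lemma \ref{lem_eight} the function $n$ represents an element $a$ which is negative on $B_1$. The set $\{n^a=8\}$ is the union of the $l-1$ basic sets $B_j\cap\{a>0\}$, $j\geq2$. By induction on $l$, we may assume that $n\leq6$.

\smallskip

\noindent{\it Removal of the value $2$.} We decompose this new function $n$ as $\sum\nu(a_i)$. We obtain $\{n=2\}=B_1\cup\dots\cup B_l$, where each $B_j$ is basic and $n$ represents an element $b_j$ which is negative on $B_j$, namely one of the $a_i$. If $l>0$, we take $a=b_1$. Then $n^a\leq6$, and $\{n^a=2\}$ is the union of the $l-1$ basic sets $B_j\cap\{a>0\}$, $j\geq2$. By Lemma \ref{lem_two}, for each of these sets $n^a$ represents an element which is negative on it. We conclude by induction on $l$.
\end{proof}

We can now prove the statements of the introduction.

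\begin{proof}[Proof of Theorem \ref{main}]
(1) By Lemma \ref{lem_torus}, the classes of $G$ and $G'$ are $G(n)$ and $G(n')$ for some $n,n'\in\cN$. The equality $s_G=s_{G'}$ means that $\kappa\circ n=\kappa\circ n'$. Proposition \ref{prop_normal} yields $G(n)=G(n')$.

\smallskip

(2) Let $n$ be the function equal to $0$, $6$, $4$ where $s$ equals $-248$, $-24$, $8$ respectively. By Lemma \ref{lem_torus} and Propositions \ref{prop_group} and \ref{prop_normal}, $s$ comes from a group split by $k'$ if and only if $n\in\cS_9$. By Proposition \ref{prop_LG}.(1), this holds if and only if each block has an integer admissible for $n$. The even integers allowed by \eqref{eq_adm} are as follows:
$$
\begin{array}{c|cccccc}
(p,q)&(0,0)&(0,4)&(0,6)&(4,4)&(4,6)&(6,6)\\ \hline
d&0&4&6&[0,8]&[2,8]&[0,6]
\end{array}
$$
A block without an admissible integer therefore contains two pairs with values $(0,p)$ and $(0,q)$, $p\neq q$, or two pairs with values $(0,0)$ and $(4,6)$. Their union is a $4$--element fan which violates $(*)$.

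Conversely, let $Y=\{\xi_1,\dots,\xi_4\}$ be a fan which violates $(*)$. The sign functions on $Y$ form an $\FF_2$--space of functions with even sum, which contains the constants and separates points. It thus consists of all eight functions with even sum. So $Y$ is a block for the pairs $\{\xi_1,\xi_2\}$ and $\{\xi_3,\xi_4\}$. The first pair forces $d=0$ and the second forces $d>0$, hence $n\notin\cS_9$.
\end{proof}

For Corollary \ref{cor_cycle} we use two known facts on a group $G$ of type $E_8$ over a field $F$ of characteristic zero.

\smallskip

(a) $G$ splits over a finite extension of $F$ whose degree has no prime factor other than $2$, $3$, $5$ (Tits \cite{T}).

\smallskip

(b) If $\cd(F)\leq2$ and $G$ splits over a cyclic extension of $F$ of degree $2$, $3$ or $5$, then $G$ is split (Gille \cite{G1}, see also \cite{G2}).

\begin{proof}[Proof of Corollary \ref{cor_cycle}]
Let $G$ be the given group and let $G'$ be its twist by $X$. Then $X$ has a point over an extension $F$ of $k$ if and only if $G_F\cong G'_F$. For each prime $p$, we have to find such an $F$ of finite degree prime to $p$. For $p\geq7$, we apply (a) twice.

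Let $p\in\{2,3,5\}$, and let $k_p$ be the fixed field of a Sylow $p$--subgroup of the absolute Galois group of $k$. Every finite extension of $k_p(\sqrt{-1})$ is a tower of cyclic extensions of degree $p$. By (b), the groups $G$ and $G'$ split over $k_p(\sqrt{-1})$. If $p$ is odd, this field is $k_p$. If $p=2$, then $k_2$ is formally real and its real closures are real closures of $k$, so Theorem \ref{main}.(1) applies over $k_2$. In both cases $X(k_p)\neq\emptyset$, and a point is defined over a finite subextension of $k_p/k$.
\end{proof}

The normal form also gives a Hasse principle for isotropy.

\begin{corollary}\label{cor_isotropy}
Let $G$ be a $k$--group of type $E_8$ which splits over $k'$. If $G$ is isotropic over every real closure of $k$, then $G$ is isotropic.
\end{corollary}

\begin{proof}
By Proposition \ref{prop_normal}, the class of $G$ is $G(n)$ for a function $n$ with values in $\{4,6\}$. For $r=7$, the integer $d=2$ is admissible for $n-1$ on every block, so that $n-1\in\cS_7$. Hence $G\cong G_t$ for a tuple $t$ with $t_8=1$ and $t_9=-1$. By \eqref{eq_rank1}, the subgroup of $G_t$ attached to the root $\varepsilon_8-\varepsilon_9$ is split.
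\end{proof}

\begin{remarks}
$a)$ The hypothesis of Corollary \ref{cor_HP} holds if $k$ is the function field of a surface over a real closed field, by de Jong, He and Starr \cite{dJHS}. It also holds if $k$ is a finite extension of $\RR((x,y))$, by \cite{CGP}. Whenever it holds, Theorem \ref{main} identifies $H^1(k,G)$ with the set of locally constant functions satisfying $(*)$.

\smallskip

$b)$ By fact (b), a $k$--group of type $E_8$ which splits over a tower of cyclic extensions of degrees $2$, $3$ and $5$ already splits over $k'$. Theorem \ref{main} thus applies to all these groups.
\end{remarks}

\section{Appendix: spaces of orderings in dimension two}

We prove Proposition \ref{prop_LG}. By a form we mean a diagonal quadratic form $\varphi=\langle a_1,\dots,a_r\rangle$ with $a_i\in k^\times$. Its signature is the function $r-2\sum\nu(a_i)$.

A \emph{subspace} $Z$ of $\Omega$ is the set of orderings at which all the elements of a given subset of $k^\times$ are positive. Two forms are \emph{isometric on $Z$} if they have the same dimension and the same signature on $Z$. A form is \emph{isotropic on $Z$} if it is isometric on $Z$ to some $\langle1,-1\rangle\perp\varphi'$. It \emph{represents $b$ on $Z$} if it is isometric on $Z$ to some $\langle b\rangle\perp\varphi'$. We need the following results, which hold for any formally real field.

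\smallskip

(M1) If $\varphi$ and $\psi$ have positive dimension and $\varphi\perp\psi$ is isotropic on $\Omega$, there exists $b\in k^\times$ such that $\varphi$ represents $b$ and $\psi$ represents $-b$ on $\Omega$ \cite[\S 2.2]{Ma}.

\smallskip

(M2) A locally constant function $\Omega\to\ZZ$ is the signature of a form provided this is true of its restriction to each finite subspace. This follows from the representation theorem of Becker and Br\"ocker \cite{BB}, see \cite[\S 3.2]{Ma}.

\smallskip

(M3) A form which is isotropic on each finite subspace is isotropic on $\Omega$ (the isotropy theorem \cite[\S 4.3]{Ma}).

\smallskip

(M4) A finite subspace, equipped with its sign functions, is built from one-point spaces by direct sums and extensions (the structure theorem \cite[\S 4.2]{Ma}).

\smallskip

\noindent In (M4), a direct sum is a disjoint union on whose parts the sign functions can be chosen independently. The extension of a space $Y_0$ is the set $Y_0\times\FF_2$, with sign functions $(y,e)\mapsto f(y)+ce$ modulo $2$, where $f$ is a sign function on $Y_0$ and $c\in\FF_2$.

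\begin{lemma}\label{lem_blocks}
Under our assumption $\cd(k')\leq2$, each finite subspace of $\Omega$ is a direct sum of points and blocks.
\end{lemma}

\begin{proof}
The exact sequence
$$
H^2(k,\ZZ/2\ZZ)\xrightarrow{\ (-1)\cup\ }H^3(k,\ZZ/2\ZZ)\longrightarr H^3(k',\ZZ/2\ZZ)=0
$$
and Merkurjev's theorem \cite{Me} show that each symbol $(a)\cup(b)\cup(c)$ is a sum of symbols $(-1)\cup(a')\cup(b')$. We restrict this relation to the real closures. It follows that a product of three sign functions is, modulo $2$, a sum of products of two sign functions. Consequently no subset of $\Omega$ can be identified with $\FF_2^3$ in such a way that the sign functions restrict exactly to the affine functions.

By (M4), a finite subspace is a direct sum of points and of extensions $Y=Y_0\times\FF_2$. In turn, $Y_0$ is a direct sum of points and of extensions $Y_1\times\FF_2$. If some $Y_1$ had two distinct points $y,y'$, then $\{y,y'\}\times\FF_2\times\FF_2$ would be a subset of the excluded kind. So $Y_0$ is a direct sum of spaces having at most two points, and every function $Y_0\to\{0,1\}$ is a sign function. This means that $Y$ is a block for the pairs $\{y\}\times\FF_2$.
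\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_LG}]
(1) Let $Z$ be a finite subspace. On each of the summands given by Lemma \ref{lem_blocks}, the function $m$ is a sum of $r$ sign functions. For a point, this is because $0\leq m\leq r$. Hence $m|_Z$ is a sum of $r$ sign functions, and $r-2m$ is the signature on $Z$ of a form of dimension $r$.

By (M2), $r-2m$ is the signature of a form $\varphi$, which we take of minimal dimension. We have $\dim\varphi\equiv r\pmod2$. If $\dim\varphi>r$, then $\varphi$ is isotropic on every finite subspace, hence on $\Omega$ by (M3), contrary to minimality. Thus $\dim\varphi\leq r$. Adding hyperbolic planes gives a form of dimension $r$ and signature $r-2m$, so that $m\in\cS_r$.

\smallskip

(2) Let $\varphi$ be a form of dimension $r$ and signature $r-2m$. Write $B=\{c_1>0,\dots,c_l>0\}$ and put $\pi=\langle1,c_1\rangle\otimes\dots\otimes\langle1,c_l\rangle$. The form $\pi$ is positive definite on $B$ and has signature zero elsewhere.

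Let $Z$ be a finite subspace. We use the hypothesis on the summands of $Z$ which are blocks, and the inequality $m>0$ on those which are points of $B$. We obtain an element $b_Z\in k^\times$, negative on $B\cap Z$, which $\varphi$ represents on $Z$. The forms $\pi$ and $-b_Z\pi$ are isometric on $Z$, so $\pi$ represents $-b_Z$ on $Z$. Hence $\varphi\perp\pi$ is isotropic on $Z$.

By (M3) and (M1), there is $b\in k^\times$ such that $\varphi$ represents $b$ and $\pi$ represents $-b$ on $\Omega$. The first condition says that $m$ represents $b$, and the second implies that $b$ is negative on $B$.
\end{proof}

\end{document}
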